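\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

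\begin{document}
\title[Singularities of word maps without convolution]{Singularities of word maps without convolution: a Birch theorem for semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singularities of a word map are governed by two invariants of the word: its primitivity rank, and the maximal number $k$ of occurrences of a variable. If the primitivity rank is large in terms of $k$, then on every semisimple group the word map is flat with reduced fibers of rational singularities (abbreviated (FRS)), and the word measure is almost uniform in $L^\infty$ on compact $p$-adic groups. No convolution structure is assumed, and the same holds for systems of words.

This follows from an analogue of the small subalgebra theorem of Ananyan and Hochster: every word map is the composition of an (FRS) word map and a word map whose length is bounded in terms of $k$.

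For sparse systems we obtain polynomial bounds that do not depend on the number of words. It follows that a random word of length $r^{21/20}$ in $r$ variables is (FRS) on all semisimple groups at once, and that polygonal complexes with large faces have representation varieties with rational singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{Waring type problems}
A word $w\in F_r$ defines a map $\varphi_w:G^r\to G$ for every group $G$. The convolution $w_1*w_2$ is the product of $w_1$ and $w_2$ written in disjoint variables. Probabilistic Waring type problems ask how many convolutions are needed before the fibers become equidistributed, uniformly over a family of groups. They were solved for finite simple groups by Larsen, Shalev and Tiep \cite{LST19}, and for compact simple Lie groups of large rank by Avni, Glazer, Keevash and Lifshitz \cite{AGKL}, following \cite{AGL}.

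For compact $p$-adic groups the problem is geometric. A morphism of smooth varieties is \emph{(FRS)} if it is flat and its fibers are reduced with rational singularities. Glazer and Hendel \cite{GH} related this property to $L^\infty$-equidistribution over the rings $\Z/p^j\Z$. They proved that for a word of length $\ell$ and any semisimple group, $\varphi_w^{*t}$ is (FRS) at the point $(e,\dots,e)$ once $t$ exceeds a polynomial in $\ell$, and they asked for a global statement \cite[Question 1.15]{GH}. The global statement for the commutator is due to Aizenbud and Avni \cite{AA16}, with improvements in \cite{Bud21,GH,HSS24}.

\subsubsection{From Waring to Birch}
All these results concern convolutions, whose Fourier coefficients factor as products. In number theory, the corresponding restriction to diagonal equations was removed by Birch \cite{Bir62} and Schmidt \cite{Sch85}. They showed that what matters is that a suitable rank of the equations be large compared with their degree. Ananyan and Hochster \cite{AH20} proved that every system of polynomials of bounded degree can be expressed through boundedly many polynomials of high rank. Kazhdan and Ziegler \cite{KZ21} showed that high rank implies rational singularities.

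\begin{question}\label{q:main}
Is there a notion of rank for words such that words of high rank are (FRS) on all semisimple groups? What can be said about the singularities of the remaining words?
\end{question}

We answer both parts. The role of the rank is played by Puder's primitivity rank, and the role of the degree by the number of times a variable is used.

\subsection{Main results}

\subsubsection{Words of high rank}
A \emph{system} is a tuple $\bw=(w_1,\dots,w_m)$ of non-trivial reduced words in $F_r$. It defines a map $\varphi_\bw:G^r\to G^m$.

\begin{defn}
\begin{enumerate}
\item The \emph{multiplicity} of $\bw$ is the maximal number of times that a variable, or its inverse, occurs in $w_1,\dots,w_m$ together.
\item The \emph{primitivity rank} $\prk(\bw)$ is the least rank of a subgroup $H\le F_r$ that contains $w_1,\dots,w_m$, but in which this tuple is not part of a basis. It is $\infty$ if there is no such $H$.
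\end{enumerate}
\end{defn}

For $m=1$ this is the invariant $\pi(w)$ of \cite{Pud14,PP15}. Write $\Z_q$ for the ring of integers of the unramified $p$-adic field with residue field $\mathbb F_q$.

\begin{defn}\label{def:uniform}
A system $\bw$ is \emph{uniform} if the following holds for every simply connected semisimple Chevalley group $G$. As $q\to\infty$ through powers of primes outside a finite set, the image of Haar measure under $\varphi_\bw:G(\Z_q)^r\to G(\Z_q)^m$ has a density that tends to $1$ uniformly.
\end{defn}

In the terminology of \cite{GH}, $\varphi_\bw$ is almost $\{\Z_q\}$-uniform in $L^\infty$. This implies that $\varphi_\bw$ is (FRS) on every semisimple group in characteristic zero, with geometrically irreducible fibers if the group is simply connected (Fact \ref{fact:GH}).

\begin{theorem}\label{thmA}
For all $k,m$ there is a constant $C(k,m)$ such that every system $\bw$ of $m$ words, with multiplicity at most $k$ and $\prk(\bw)>C(k,m)$, is uniform. In particular, $\varphi_\bw:G^r\to G^m$ is (FRS) for every semisimple group $G$.
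\end{theorem}

The constant depends neither on $G$, nor on the number of variables, nor on the lengths of the words.

\subsubsection{The structure of an arbitrary word map}
Theorem \ref{thmA} is deduced from the following statement, which makes no assumption on the rank.

\begin{theorem}\label{thmB}
Let $\bw$ be a system of $m$ words of multiplicity at most $k$. There are a uniform system $\bb=(b_1,\dots,b_N)$, consisting of subwords of the $w_f$, and a system $\bW$ in $F_N$ of total length at most $C(k,m)$, such that $N\le C(k,m)$ and
\[
w_f=W_f(b_1,\dots,b_N)\qquad(1\le f\le m).
\]
Thus $\varphi_\bw=\varphi_\bW\circ\varphi_\bb$, where $\varphi_\bb$ is (FRS) on every semisimple group.
\end{theorem}

So a finite list of words accounts for the behavior of all words of multiplicity at most $k$.

\begin{cor}\label{cor:finite}
Given $k$ and $m$, there is a finite list of systems with the following property. For every $\bw$ as in Theorem \ref{thmB} there is $\bW$ in the list such that, for every simply connected semisimple Chevalley group $G$:
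\begin{enumerate}
\item The fibers $\varphi_\bw^{-1}(g)$ and $\varphi_\bW^{-1}(g)$ have the same codimension and the same log canonical threshold, for every $g\in G(\C)^m$.
\item For $q\to\infty$ as in Definition \ref{def:uniform}, the measures induced by $\bw$ and $\bW$ on $G(\Z_q)^m$ agree up to a factor $1+o(1)$, uniformly over all measurable sets.
\end{enumerate}
\end{cor}

\subsubsection{Sparse systems and random words}
When the words overlap little, a different argument gives a polynomial bound that is independent of $m$. In the next definition the words need not be reduced.

\begin{defn}
A tuple $\bw$ is \emph{$(k,t,p)$-sparse}, where $k,t\geq1$, if there is a set $V$ of variables, called \emph{active}, such that:
\begin{enumerate}
\item Each active variable occurs at most once in each word, and in at most $k$ words.
\item Two different words have at most $t$ active variables in common.
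\item Each word contains at least $p$ active variables.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thmC}
Let $\bw$ be $(k,t,p)$-sparse with $p\ge2^{19}t^2k^8$. Then $\varphi_\bw$ is (FRS) for every semisimple group $G$, and its fibers have terminal singularities.
\end{theorem}

This extends the theorem of Aizenbud and Avni on surface groups to branched complexes.

\begin{cor}\label{cor:complex}
Let $\Sigma$ be a finite connected polygonal complex. Assume that no face runs twice through an edge, that two faces share at most one edge, that each edge lies in at most $k$ faces, and that each face has at least $2^{19}k^8$ sides. Then, for every complex semisimple group $G$, the scheme $\mathrm{Hom}(\pi_1\Sigma,G)$ is a normal local complete intersection of dimension $(1-\chi(\Sigma))\dim G$ with rational singularities.
\end{cor}

\begin{theorem}\label{thmD}
Let $w_1,\dots,w_m$ be words in $r$ variables whose letters are chosen independently and uniformly. Assume that each has length at least $\sqrt r$, and that the total length is at most $r^{21/20}$. With probability tending to $1$ as $r\to\infty$, the conclusion of Theorem \ref{thmC} holds for $\bw$, for all semisimple groups simultaneously.
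\end{theorem}

\subsection{Further discussion of the main results}
Neither hypothesis of Theorem \ref{thmA} can be dropped. A square $u^2$ has primitivity rank $1$ and is not flat on $\mathrm{SL}_2$. The word $x_1^k\cdots x_r^k$, with $k\geq2$, has primitivity rank $r$, but it is not flat on all the groups $\mathrm{SL}_n$ if $r<k$ \cite[Example 1.17]{GH}.

Convolutions are the diagonal case of Theorem \ref{thmA}, because the primitivity rank is additive under convolution \cite[\S6]{Pud14}. Hence $w^{*t}$ is (FRS) on all semisimple groups once $t>C(k,1)$. Our constant comes from Ramsey's theorem and an iteration, and is very large. We do not obtain the polynomial dependence asked for in \cite[Question 1.15]{GH}. The finite set of excluded primes depends on $G$ and $\bw$, as it does in \cite{GH}.

Becker, Breuillard and Varj\'u studied fibers of random words for a fixed group and a fixed number of variables; see the survey \cite{BG}. Theorem \ref{thmD} concerns a different range. The number of variables grows, and the group is allowed to be arbitrarily large compared with the words.

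\subsection{Methods and main ideas of the proofs}

\subsubsection{Theorems \ref{thmA} and \ref{thmB}}
In Section \ref{sec:jac} we find a combinatorial condition under which the leading term of a Jacobian minor of a word map can be computed on the wonderful compactification. The leading weight is a multiple of $2\rho$. This gives a lower bound on the log canonical threshold of the minor that does not depend on $G$. The degeneration to a highest weight vector used here is standard in computations of $\alpha$-invariants. Glazer, Hendel and Sodin \cite{GHS} used thresholds of Jacobians to bound pushforward measures, and we combine their idea with the usual quasirandomness estimate (see \cite{Gow08}).

In Section \ref{sec:reg} we assume a small cancellation condition. After most variables are fixed, Ramsey's theorem exhibits the words as a long random walk on a bounded power of $G$. Each step of the walk contracts a suitable representation by a fixed power of its dimension. This replaces the factorization of Fourier coefficients. A regularization procedure, modelled on those of \cite{Sch85,AH20}, reduces every system to this case.

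\subsubsection{Theorems \ref{thmC} and \ref{thmD}}
Section \ref{sec:sparse} works with jet schemes. A version of the rank bound for design matrices \cite{BDWY11,DGOS18} shows that a given covector is rarely critical. If a fiber had a large critical locus, we could use this bound repeatedly to produce covectors with larger and larger orbits, which is impossible.

\subsection{Conventions}
\begin{itemize}
\item A \emph{letter} is a variable or its inverse. An $X$-letter is a letter whose variable lies in $X$. Subwords are linear, not cyclic.
\item Semisimple groups are connected. The (FRS) property is unaffected by field extensions and central isogenies, so we work with Chevalley groups.
\item In Sections \ref{sec:pre}--\ref{sec:reg}, $\Gamma=G(\Z_q)$ with $G$ simply connected, and $\E$ is integration against Haar probability measure. We always exclude a finite set of residue characteristics. This set, and the constants denoted by $C$, may depend on $G$ and on the words, but not on $q$.
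\item Numbered references to \cite{GH} are to the arXiv version.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Known results on word maps}

\begin{fact}\label{fact:GH}
\begin{enumerate}
\item If $\bw$ is uniform and $G$ is simply connected, then $\varphi_\bw$ is (FRS) with geometrically irreducible fibers \cite[Theorem 9.3]{GH}. All its jet maps are then flat and surjective \cite[Corollary 3.12]{GH}.
\item The sum $\zeta_\Gamma(6)=\sum_{\chi\in\mathrm{Irr}(\Gamma)}\chi(1)^{-6}$ tends to $1$ as $q\to\infty$. By Frobenius' formula it is the density at $e$ of a product of four commutators, so this is contained in \cite[Corollary 1.14]{GH}; see also \cite{AA18}.
\item For a semisimple Lie algebra $\mathfrak g$, all jet maps of $\mathfrak g^8\to\mathfrak g$, $(X_i,Y_i)\mapsto\sum_{i=1}^4[X_i,Y_i]$, are flat \cite[Theorem 6.1 and Corollary 3.12]{GH}.
\end{enumerate}
\end{fact}

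\subsection{Two $p$-adic estimates}
We write $\lct(h)$ for the log canonical threshold of a function or section $h$, minimized over all complex points. We use the standard facts that it is lower semicontinuous in families of divisors on a projective variety, and that the threshold at a point does not increase under restriction to a smooth subvariety \cite{Mus12}.

\begin{lem}\label{lem:padic}
\begin{enumerate}
\item If $0\ne h\in\mathbb Q[G^a]$ and $0<\delta<\lct(h)$, then $\int_{\Gamma^a}|h|^{-\delta}\le C$.
\item Let $\Psi:G^a\times G^b\to G^n$ be a word map. Let $h$ be the determinant of its derivative along $n\dim G$ fixed left or right invariant vector fields on $G^a$, defined over $\mathbb Q$. For $y\in\Gamma^b$ and $\eta>0$, restrict Haar measure on $\Gamma^a$ to $\{|h(\cdot,y)|\ge\eta\}$. The image of this measure under $\Psi(\cdot,y)$ has density at most $C/\eta$.
\end{enumerate}
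\end{lem}

\begin{proof}
(1) follows from Denef's formula for a log resolution with good reduction \cite{Den87}.

(2) Cover $G^a$ by finitely many affine charts with \'etale coordinates, defined over a localization of $\Z$. Where $|h|\ge\eta$, some maximal minor of $d\Psi$ in these coordinates has absolute value at least $\eta$. Append to $\Psi(\cdot,y)$ the coordinates that are not involved in this minor. We obtain a map between varieties of equal dimension, with Jacobian at least $\eta$ on the set in question. By B\'ezout's theorem, the number of non-degenerate points in a fiber is bounded independently of $y$ and $q$. Now change variables and integrate out the appended coordinates.
\end{proof}

\subsection{The wonderful compactification}\label{sub:wonder}
Let $G$ be adjoint, with maximal torus $T$, opposite maximal unipotent subgroups $U^\pm$ and simple roots $\alpha_1,\dots,\alpha_l$. Let $2\rho=\sum n_i\alpha_i$ be the sum of the positive roots. For $g$ in the big cell $U^-TU^+$, write $[g]$ for its $T$-component. On this cell the invariant volume form is
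\begin{equation}\label{eq:haar}
\omega=(2\rho)(t)\,du^-\wedge d\log t\wedge du^+ .
\end{equation}

We use the following facts about the wonderful compactification $\overline G$ \cite{DP83}, \cite[Chapter 6]{BK05}. It is a smooth projective $G\times G$-variety with a unique closed orbit $Z\simeq G/B\times G/B$. The coordinates $z_i=\alpha_i(t)^{-1}$ embed $T$ in $\mathbb A^l$, and the map $(g,t,g')\mapsto gtg'$ extends to a smooth morphism $G\times\mathbb A^l\times G\to\overline G$. The boundary divisors $D_i$ pull back to $\{z_i=0\}$, and $Z$ pulls back to $\{z=0\}$. The line bundle $L=\cO(\sum n_iD_i)$ restricts to $L_{2\rho}\boxtimes L_{2\rho}$ on $Z$. Finally, $H^0(\overline G,L^k)=\bigoplus_{\mu\le2k\rho}V_\mu^*\otimes V_\mu$, where $\mu$ is dominant, and restriction to $Z$ is the projection onto the summand $\mu=2k\rho$.

\section{Jacobians of word maps}\label{sec:jac}

\subsection{Functions of exact degree}
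In this subsection and the next, $G$ is adjoint. Write each variable as $x=g_xt_xg'_x$. Let $(\cO,\mm)$ be the local ring of $(G\times\mathbb A^l\times G)^r$ at the generic point of $\{z=0\}$.

\begin{defn}
A function $h\in\C[G^r]$ has \emph{exact degree} $(k_x)_x$ if $h/\prod_x(2\rho)(t_x)^{k_x}$ is a unit of $\cO$.
\end{defn}

Equivalently, $h$ is a section of $\boxtimes_xL^{k_x}$ on $\overline G^r$ that does not vanish identically on $Z^r$. Exact degrees add under multiplication.

\begin{lem}\label{lem:lct}
If $h$ has exact degree $(k_x)_x$ and $k_x\le K$ for all $x$, then $\lct(h)\ge1/(2K)$.
\end{lem}

\begin{proof}
Regard $h$ as a section on $\overline G^r$. The space of sections has a unique highest weight for $(G\times G)^r$, of multiplicity one. Let $h_0$ be a vector of this weight. Since $h|_{Z^r}\ne0$, a generic translate of $h$ has a non-zero component along $h_0$. A regular dominant one-parameter subgroup then degenerates its divisor to that of $h_0$. Hence $\lct(h)\ge\lct(h_0)$.

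The set of points where the threshold of $h_0$ is minimal is closed and stable under a Borel subgroup, so it contains a fixed point. The orbit of this point is complete, so the point lies in $Z^r$. Therefore $\lct(h_0)\ge\lct(h_0|_{Z^r})$.

Now $Z^r$ is a flag variety, and the divisor of $h_0|_{Z^r}$ is a sum of Schubert divisors with coefficients at most $2K$. By Pasquier's theorem \cite{Pas} (see also \cite{Smi}), a sum of Schubert divisors with coefficients in $[0,1)$ is klt. The lemma follows.
\end{proof}

\subsection{Marked systems}
Let $W=y_1\cdots y_s$ be a reduced word. Its \emph{ends} are the letters $y_1$ and $y_s^{-1}$. Its \emph{turns} are the unordered pairs $\{y_i^{-1},y_{i+1}\}$.

\begin{defn}
Let $X$ be a set of variables. A system $(W_1,\dots,W_n)$ is \emph{$X$-marked} if each $W_a$ has a \emph{private} turn, which occurs only once in the whole system, such that the $2n$ ends and the $2n$ letters of the private turns are $4n$ distinct $X$-letters.
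\end{defn}

\begin{prop}\label{prop:marked}
Let $\bW=(W_1,\dots,W_n)$ be $X$-marked, and let $k_x$ be the number of occurrences of the variable $x$. There are $n\dim G$ left or right invariant vector fields in the variables of $X$, defined over $\mathbb Q$, along which the determinant $h$ of the derivative of $\varphi_\bW$ has exact degree $(k_x)_x$.
\end{prop}

\begin{proof}
Let $\dot w_0$ represent the longest element of the Weyl group. For a letter $y=x^{-1}$ put
\[
g_y=(g'_x)^{-1}\dot w_0,\qquad t_y=\dot w_0^{-1}t_x^{-1}\dot w_0,\qquad g'_y=\dot w_0^{-1}g_x^{-1}.
\]
Then every letter satisfies $y=g_yt_yg'_y$ and $g'_y=\dot w_0^{\pm1}(g_{y^{-1}})^{-1}$. The $2r$ elements $g_y$ are independent coordinates on $(G\times G)^r$. Moreover, $(2\rho)(t_{x^{-1}})=(2\rho)(t_x)$, and $\beta(t_y)^{-1}\in\mm$ for every positive root $\beta$.

\emph{Step 1: the Gauss decomposition of a word.} A reduced word $y_1\cdots y_s$ equals $c_0t_{y_1}c_1\cdots t_{y_s}c_s$, where
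\[
c_0=g_{y_1},\qquad c_i=g'_{y_i}g_{y_{i+1}}\quad(0<i<s),\qquad c_s=g'_{y_s}.
\]
Since $y_i^{-1}\ne y_{i+1}$, each $c_i$ is an $\cO$-point of the big cell. We claim that
\begin{equation}\label{eq:gauss}
c_0t_{y_1}c_1\cdots t_{y_s}c_s=A^-\cdot\tau\,t_{y_1}\cdots t_{y_s}\cdot A^+,\qquad A^\pm\in U^\pm(\cO),\quad\tau\in T(\cO).
\end{equation}
We also claim that, modulo $\mm$, the element $A^-$ is the $U^-$-component of $c_0$, the element $A^+$ is the $U^+$-component of $c_s$, and $\tau=\prod_i[c_i]$.

Indeed, multiply such an expression on the right by a further factor $tc$. We have $A^+tc=t\,(t^{-1}A^+t)\,c$, and $t^{-1}A^+t\equiv1$. So $(t^{-1}A^+t)c$ has a Gauss decomposition over $\cO$ that is congruent to that of $c$. Moving its $U^-$-component to the left, past the torus elements, makes that component congruent to $1$. The claim follows by induction.

\emph{Step 2: the leading term.} Left translations of $g_x$ and right translations of $g'_x$ lift the invariant vector fields in the variable $x$. They fix the $t_x$ and preserve $\cO$ and $\mm$. By \eqref{eq:haar} and \eqref{eq:gauss}, for any choice of these fields we have $h/\prod_x(2\rho)(t_x)^{k_x}\in\cO$. Up to a unit, its residue is the determinant, along the same fields, of the derivative of the rational map
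\[
\Theta:(g_y)_y\longmapsto(A^-_a,\tau_a,A^+_a)_{a\le n}\bmod\mm\ \in\ (U^-\times T\times U^+)^n .
\]
It remains to show that at some point $\Theta$ is a submersion with respect to the coordinates $g_y$ indexed by $X$-letters.

\emph{Step 3: the map $\Theta$.} For $s\in\mathbb A^l$ put
\[
\gamma(s)=\prod_{i=1}^l\phi_i\begin{pmatrix}s_i&-1\\1&0\end{pmatrix},
\]
where $\phi_i:\mathrm{SL}_2\to G$ corresponds to $\alpha_i$. Only the $i$-th factor contributes to the $i$-th fundamental principal minor, computed in the simply connected cover. Hence $[\gamma(s)]=\prod_i\alpha_i^\vee(s_i)$ when all $s_i\ne0$.

Let $y_ay'_a$ be the subword of $W_a$ that gives its private turn. Choose the $g_y$ generically subject to the conditions $g'_{y_a}g_{y'_a}=\gamma(0)$. These conditions involve disjoint pairs of coordinates, and no other turn involves one of these pairs. So all the other elements $c_i$ of all the words lie in the big cell.

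Now vary only the coordinates $g_{y'_a}$, in such a way that $g'_{y_a}g_{y'_a}=\gamma(s_a)$. Then $\tau_a$ equals $\prod_i\alpha_i^\vee(s_{a,i})$ times a $T$-valued function that is regular near $(s_1,\dots,s_n)=0$. The matrix of logarithmic derivatives of $(\tau_a)_a$ with respect to the $s_{a,i}$ therefore tends to an invertible matrix at $0$. So it is invertible at generic points nearby.

The $A_a^\pm$ do not change under this variation. Each of them is a submersive function of the coordinate of one end, and the ends are distinct. The Jacobian of $\Theta$ thus has a block triangular maximal minor with non-zero diagonal blocks.
\end{proof}

\subsection{Marking a product of copies}
Let $X$ and $Y$ be disjoint sets of variables. Call $(v_1,\dots,v_n)$ a \emph{$k$-step} if the $v_a$ are distinct reduced words in $X\cup Y$, each begins and ends with an $X$-letter, and together they contain at most $2k$ occurrences of $X$-letters. In particular $n\le2k$.

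Let $\widetilde X$ be the union of disjoint copies $X^{(1)},\dots,X^{(14k)}$ of $X$, and put
\begin{equation}\label{eq:copies}
\widetilde v_a=v_a(X^{(1)},Y)\,v_a(X^{(2)},Y)^{-1}\,v_a(X^{(3)},Y)\cdots v_a(X^{(14k)},Y)^{-1}.
\end{equation}

\begin{lem}\label{lem:marking}
There is $K=K(k)$ with the following property. For every $k$-step, some automorphism of $F(\widetilde X\cup Y)$ that fixes $Y$ carries $(\widetilde v_a)_a$ to an $\widetilde X$-marked system $\bW$. In $\bW$, each variable of $\widetilde X$ occurs at most $K$ times, and each $y\in Y$ occurs at most $K$ times as often as in $(v_a)_a$.
\end{lem}

\begin{proof}
For a fixed copy of $X$, the corresponding factors $s_1,\dots,s_n$ in \eqref{eq:copies} are distinct reduced words that begin and end with letters of that copy. We use two observations.

(i) In a product $AB$ of reduced words, a letter of $A$ whose variable does not occur in $B$ survives reduction, together with everything before it.

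(ii) Let $z$ be a letter of a given copy, and let $P$ be a word that does not involve this copy. The automorphism $z\mapsto P^{-1}z$ sends $s_b$ to $P^{-e}\hat s_bP^{e'}$. Here $e=1$ if $s_b$ begins with $z$ and $e=0$ otherwise, $e'\in\{0,1\}$, and $\hat s_b$ is a reduced word with the same first and last letters as $s_b$. Indeed, if two consecutive letters of the copy are mutually inverse, then the non-trivial word between them is only replaced by a conjugate. So no letter of the copy cancels.

\emph{Left ends.} We use the first $2n$ copies, two at a time. Suppose that the first $2(a-1)$ factors of the words have been transformed into $L_1,\dots,L_n$, and that $L_1,\dots,L_{a-1}$ begin with letters from $a-1$ different copies. Let $(s_b)_b$ and $(s'_b)_b$ be the next two factors. Apply (ii) with $z$ the first letter of $s'_a$ and $P=L_as_a$.

The $a$-th word becomes $\hat s'_aP^{e'}$, which begins with $z$. For $b<a$, the $b$-th word becomes
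\[
L_b\cdot s_bs_a^{-e}\cdot L_a^{-e}\cdot\hat s'_b\cdot P^{e'}.
\]
The word $s_bs_a^{-e}$ does not lie in $F(Y)$. For $e=1$ this is because $s_b$ and $s_a$ are distinct and neither begins with a $Y$-letter. Multiplying the displayed factors from left to right and using (i), we see that the first letter of $L_b$ survives. After $n$ stages the left ends lie in $n$ different copies.

\emph{Right ends.} Apply the same procedure to the inverse words, using the last $2n$ copies.

\emph{Private turns.} At least $3n$ copies remain. Assign three consecutive ones to each $a$, with factors $(s_b)_b$, $(s'_b)_b$, $(s''_b)_b$. Apply (ii) with $z$ the first letter of $s''_a$ and $P=s'_a$. In the $b$-th word, these three factors become
\[
s_b\cdot s'_b(s'_a)^{-e}\cdot\hat s''_b\cdot(s'_a)^{e'}.
\]
The second term is trivial exactly when $b=a$. So a letter of the first copy is adjacent to a letter of the third copy at exactly one place in the system, and this place is in the $a$-th word. This gives the private turn.

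The middle blocks, and any unused factors, begin and end with letters of their own copies. Hence there is no cancellation between blocks, and the resulting system is marked.

Finally, call the $X$-letters and the maximal $Y$-subwords of the $v_a$ \emph{syllables}. The $\widetilde v_a$ are products of a number of copies of syllables that is bounded in terms of $k$. This remains true after each of the at most $6k$ substitutions, which gives the bounds on occurrences.
\end{proof}

\subsection{A step contracts large representations}
From now on $G$ is again simply connected, and we pull functions back from the adjoint group. This does not change their thresholds.

\begin{prop}\label{prop:contract}
Let $v=(v_1,\dots,v_n)$ be a $k$-step. There is a function $h$ on $G^{\widetilde X}\times G^Y$ of exact degree at most $K$ in each variable of $\widetilde X$, and at most $K$ times the number of occurrences in $v$ in each variable of $Y$, with the following property.

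Let $0<\delta\le\frac12$, and let $\Pi$ be a unitary representation of $\Gamma^n$ whose irreducible constituents all have dimension at least $d$. Then for every $y\in\Gamma^Y$,
\[
\bigl\|\E_{x\in\Gamma^X}\,\Pi(v(x,y))\bigr\|_{\mathrm{op}}\le C\,d^{-\delta/(28k)}\int_{\Gamma^{\widetilde X}}|h(\widetilde x,y)|^{-\delta}\,d\widetilde x .
\]
\end{prop}

\begin{proof}
Take $\bW$ from Lemma \ref{lem:marking} and $h$ from Proposition \ref{prop:marked}. Denote the operator by $M$ and the integral by $I$. We may assume that $h$ is integral, so $I\ge1$.

The automorphism in Lemma \ref{lem:marking} preserves Haar measure on $\Gamma^{\widetilde X}$ for each fixed $y$. Hence $(MM^*)^{7k}=\Pi(\mu)$, where $\mu$ is the law of $\bW(\widetilde x,y)$. Write $\mu=\mu_1+\mu_2$, according to whether $|h|\ge d^{-1/2}$ or not.

The mass of $\mu_2$ is at most $d^{-\delta/2}I$. By Lemma \ref{lem:padic}(2), $\mu_1$ has a density $f\le Cd^{1/2}$, so $\|f\|_2^2\le Cd^{1/2}$. By Plancherel's formula, $\|\Pi(\mu_1)\|_{\mathrm{op}}\le d^{-1/2}\|f\|_2\le Cd^{-1/4}$. Therefore $\|M\|_{\mathrm{op}}^{14k}\le Cd^{-\delta/2}I$, and we take roots.
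\end{proof}

\section{Regular systems: proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec:reg}

\subsection{Regular systems}

\begin{defn}
A \emph{piece} of a system $\cS$ is a non-empty word that occurs, up to inversion, at two different places in the words of $\cS$. A system $\bb$ is \emph{$p$-regular} if every non-empty subsystem $\cS$ contains a word that is not a concatenation of at most $p$ pieces of $\cS$.
\end{defn}

\begin{thm}\label{thm:regular}
For all $k,N,A$ there is $p$ with the following property. Let $\bb=(b_1,\dots,b_N)$ be a $p$-regular system of multiplicity at most $k$. Then for all $\chi_1,\dots,\chi_N\in\mathrm{Irr}(\Gamma)$ and $g_1,\dots,g_N\in\Gamma$,
\[
\Bigl|\E\prod_{f=1}^N\chi_f(b_fg_f)\Bigr|\le C\Bigl(\max_f\chi_f(1)\Bigr)^{-A}.
\]
\end{thm}

\begin{cor}\label{cor:regular}
For all $k,N$ there is $p(k,N)$ such that every $p(k,N)$-regular system of $N$ words, of multiplicity at most $k$, is uniform.
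\end{cor}

\begin{proof}
Take $A=7N$. The Fourier series of the law of $\bb$ at a point $(g_f)_f$ is
\[
\sum_{(\chi_f)}\ \prod_f\chi_f(1)\cdot\E\prod_f\chi_f(b_fg_f^{-1}).
\]
The trivial characters contribute $1$. The absolute values of the other terms add up to at most $C(\zeta_\Gamma(6)^N-1)$. This tends to $0$ by Fact \ref{fact:GH}(2).
\end{proof}

\subsection{Extracting a random walk}

\begin{lem}\label{lem:ramsey}
For all $k,N$ and $T\ge3$ there is $T_0$ with the following property. Suppose that we are given $T_0$ non-overlapping non-empty subwords in a system of $N$ words of multiplicity at most $k$. Then there are $T$ of them, $I_1,\dots,I_T$, disjoint sets $X_1,\dots,X_T$ of at most two variables each, and non-overlapping subwords $R_1,\dots,R_n$ of the system, with $n\le2k$, such that, writing $Y$ for the set of remaining variables:
\begin{enumerate}
\item Every occurrence of a variable of $X_1\cup\dots\cup X_T$ lies in some $R_a$.
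\item Either $R_a$ or $R_a^{-1}$ is a concatenation $v_{1,a}c_{1,a}v_{2,a}\cdots c_{T-1,a}v_{T,a}$. Here $c_{i,a}\in F(Y)$, and $v_{i,a}$ is a word in $X_i\cup Y$ that begins and ends with an $X_i$-letter.
\item The part of $R_1$ given by $v_{i,1}$ contains $I_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X_i$ consist of the variables of the first and last letters of $I_i$. Each $X_i$ meets fewer than $2k$ of the others. So we may keep at least $T_0/(2k)$ indices for which the $X_i$ are disjoint.

Write all the words in a row, and let $P_{i,1}<\dots<P_{i,e}$ be the positions of the $X_i$-letters, where $e\le2k$. By Ramsey's theorem we may keep $T$ indices such that the following hold. The number $e$, the word containing $P_{i,j}$, and the values of $j$ giving the two extremities of $I_i$ do not depend on $i$. The relative order of the tuples $P_i$ and $P_{i'}$ is the same for all $i<i'$.

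Fix $j<e$. The intervals $[P_{i,j},P_{i,j+1}]$ either intersect pairwise or are pairwise disjoint. In the first case they have a common point, so $P_{i,j}<P_{i',j+1}$ for all $i,i'$, and we cut $\{1,\dots,e\}$ between $j$ and $j+1$. The first case occurs whenever these two positions lie in different words. In the second case, the sequences $(P_{i,j})_i$ and $(P_{i,j+1})_i$ are monotone in the same direction.

Let $\{j_0,\dots,j_1\}$ be one of the resulting parts, and suppose that its sequences increase. We claim that $P_{i,j}<P_{i',j_0}$ for $i<i'$ and $j_0\le j\le j_1$. If this holds for some $j<j_1$, then $P_{1,j+1}<P_{2,j}<P_{3,j_0}$, so by homogeneity it holds for $j+1$. Thus the intervals $[P_{i,j_0},P_{i,j_1}]$ are disjoint and appear in the order of $i$. In the decreasing case they appear in the opposite order.

Each part therefore gives a subword $R_a$ as in (2), and different parts give non-overlapping subwords. The two extremities of $I_i$ belong to the same part, since otherwise the $I_i$ would have a common point. We number this part first.
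\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Let $\pi_f$ be the unitary representation with character $\chi_f$, let $d_f$ be its dimension, and put $d=\max_fd_f$. We may assume that $d>1$.

Order the $d_f$ decreasingly. Let $d_*$ be the first of them such that the next one is at most $d_*^{1/(4k)}$, or the last one if there is no such drop. Let $\cS$ be the subsystem of words with $d_f\ge d_*$. Then
\begin{equation}\label{eq:gap}
d_*\ge d^{(4k)^{-N}},\qquad\text{and}\qquad d_f\le d_*^{1/(4k)}\quad\text{for }b_f\notin\cS .
\end{equation}
After renumbering, $b_1\in\cS$ is not a concatenation of at most $p$ pieces of $\cS$.

Suppose first that some letter of $b_1$ is not a piece of $\cS$. Its variable $x$ then occurs exactly once in $\cS$. The integral over $x$ involves the projection onto the invariants in the tensor product of $\pi_1$, or its dual, with a representation of dimension at most $d_*^{1/4}<d_1$. This projection is zero, and we are done.

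Otherwise, split off shortest prefixes of $b_1$ that are not pieces, one after the other. Each of them is a piece followed by a letter, and what is left at the end is empty or a piece. So we obtain at least $p/2$ non-overlapping subwords that are not pieces of $\cS$. Let $T$ be chosen below, take $p=2T_0$, and apply Lemma \ref{lem:ramsey}.

Fix the variables of $Y$. Let $\pi_{(a)}$ be the representation attached to the word containing $R_a$. If $R_a^{-1}$ has the form in Lemma \ref{lem:ramsey}(2), replace $R_a$ by $R_a^{-1}$ and $\pi_{(a)}$ by its dual. This transposes the matrix $\pi_{(a)}(R_a)$. On expanding the traces, $\prod_f\chi_f(b_fg_f)$ becomes a sum of at most $d^{4k}$ matrix entries of $\bigotimes_a\pi_{(a)}(R_a)$. The coefficients do not depend on the $X_i$ and are bounded by $d^N$.

The sets $X_i$ are disjoint, and the $c_{i,a}$ act by fixed unitary operators. Hence the average over all the $X_i$ satisfies
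\begin{equation}\label{eq:walk}
\Bigl|\E_{X_1,\dots,X_T}\prod_f\chi_f(b_fg_f)\Bigr|\le d^{4k+N}\prod_{i=1}^T\Bigl\|\E_{X_i}\bigotimes_a\pi_{(a)}(v_{i,a})\Bigr\|_{\mathrm{op}} .
\end{equation}

Fix $i$. The distinct words among $v_{i,1},\dots,v_{i,n}$ form a $k$-step. We view the tensor product as a representation $\Pi$ of a product of copies of $\Gamma$, one for each distinct word. Since $I_i$ is not a piece of $\cS$, an equality $v_{i,a}=v_{i,1}$ with $a\ne1$ forces $R_a$ to lie in a word outside $\cS$.

So the copy of $\Gamma$ attached to $v_{i,1}$ acts through $\pi_{(1)}\otimes\sigma$, where $\dim\sigma\le d_*^{1/2}$ by \eqref{eq:gap}. If $\pi'$ is a constituent of $\pi_{(1)}\otimes\sigma$, then $\pi_{(1)}\subseteq\pi'\otimes\sigma^*$. Therefore all constituents of $\Pi$ have dimension at least $d_*^{1/2}$.

Apply Proposition \ref{prop:contract} to each step, with $\delta=1/(4Kk)$, and let $h_i$ be the resulting functions. Integrating \eqref{eq:walk} over $\Gamma^Y$ gives
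\[
\Bigl|\E\prod_f\chi_f(b_fg_f)\Bigr|\le C\,d^{4k+N}\,d_*^{-T\delta/(56k)}\int|h_1\cdots h_T|^{-\delta},
\]
where the integral is over $Y$ and all the $\widetilde X_i$. The subwords $v_{i,a}$ do not overlap, so each variable of $Y$ occurs at most $k$ times in all of them together. Hence $h_1\cdots h_T$ has exact degree at most $Kk$ in every variable, however large $T$ is. By Lemmas \ref{lem:lct} and \ref{lem:padic}(1), the integral is at most $C$.

By \eqref{eq:gap}, it now suffices to choose $T\ge56k\,\delta^{-1}(4k)^N(A+4k+N)$. This depends only on $k,N,A$. There are finitely many possibilities for $\cS$, so the constant $C$ can be chosen independently of the characters.
\end{proof}

\subsection{Regularization}

\begin{proof}[Proof of Theorem \ref{thmB}]
Consider ways of cutting the words of $\bw$ into non-empty segments. Given such a cutting, let $\bb=(b_1,\dots,b_N)$ list the distinct segments up to inversion. This is a system of multiplicity at most $k$. The \emph{weight} of $b_i$ is the number of segments equal to $b_i^{\pm1}$, and it is at most $k$. Let $N_j$ be the number of $b_i$ of weight $j$.

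Start with no cuts, so that $N\le m$. If $\bb$ is $p(k,N)$-regular, stop. Otherwise there is a non-empty subsystem $\cS$ in which every word is a concatenation of at most $p(k,N)$ pieces of $\cS$. Fix such factorizations. Call a variable \emph{distinguished} if it occurs as the first or last letter of one of the factors. Cut each word of $\cS$ into its distinguished letters and its maximal subwords without distinguished letters. Cut the corresponding segments of $\bw$ in the same way. The new value of $N$ is at most $N+4kNp(k,N)$.

Each new part lies in one of the factors. It is either a distinguished letter, or it is flanked by distinguished letters inside that factor. The second occurrence of the factor therefore contains a new part that is equal to it up to inversion. This part is at a different place, because a non-empty reduced word is not its own inverse.

Let $j_0$ be the least weight of a word of $\cS$. We have shown that all new parts have weight at least $2j_0$. The weight of a word outside $\cS$ changes only if that word coincides with a new part. Consequently $N_j$ does not increase for $j<j_0$, and $N_{j_0}$ decreases. The vector $(N_1,\dots,N_k)$ thus decreases in the lexicographic order.

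Consider all lexicographically decreasing sequences in $\Z_{\geq0}^k$ that begin with coordinate sum at most $m$ and obey the above bound on the growth of the sum. They form a finitely branching tree with no infinite branch. By K\"onig's lemma this tree is finite. So the procedure stops with $N$ bounded in terms of $k$ and $m$.

The final system $\bb$ is uniform by Corollary \ref{cor:regular}. Reading off the segments gives $w_f=W_f(\bb)$, where $\bW$ has total length at most $kN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\bb$ and $\bW$ from Theorem \ref{thmB}. The map $\varphi_\bb$ is surjective on $\mathrm{SL}_2(\C)$, and this group satisfies no law. So $\bb$ is a free basis of a subgroup of rank $N\le C(k,m)$.

Since $\prk(\bw)>C(k,m)$, the tuple $\bw$ is part of a basis of this subgroup. Hence $\bW$ is part of a basis of $F_N$, and $\varphi_\bW$ carries Haar measure to Haar measure. It follows that $\bw$ is uniform.
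\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Use Theorem \ref{thmB}. Item (2) is immediate from the uniformity of $\bb$. By Fact \ref{fact:GH}(1), pulling back under the jet maps of $\varphi_\bb$ preserves codimension. Item (1) follows from the formula $\lct(M,Z)=\inf_j\codim(J_jZ,J_jM)/(j+1)$ of \cite{Mus02}.
\end{proof}

\section{Sparse systems: proof of Theorems \ref{thmC} and \ref{thmD}}\label{sec:sparse}

We work over $\C$. Fix $j\ge0$, and let $H=J_j(G)$ be the jet group, with Lie algebra $\hh=\mathfrak g\otimes\C[\epsilon]/(\epsilon^{j+1})$. The $j$-th jet of $\varphi_\bw$ is the word map $\varphi:H^r\to H^m$. The coefficient of $\epsilon^j$ in the Killing form identifies $\hh$ with $\hh^*$. For $\xi\in\hh$, let $h(\xi)$ be the dimension of its adjoint orbit.

\subsection{Two dimension estimates}

\begin{lem}\label{lem:growth}
For every $a\ge0$ we have $\dim\{\xi\in\hh:h(\xi)=a\}\le4a$.
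\end{lem}

\begin{proof}
Put $D=\dim\hh$. Let $S_c\subseteq\hh^4$ be the set of quadruples whose common centralizer has dimension $c$. For $(X_i)\in S_c$, the linear map $(Y_i)\mapsto\sum[X_i,Y_i]$ has rank $D-c$. By Fact \ref{fact:GH}(3), $\dim S_c+4D-(D-c)\le7D$, that is, $\dim S_c+c\le4D$.

So the variety $\{(\xi,X_1,\dots,X_4):[\xi,X_i]=0\text{ for all }i\}$ has dimension at most $4D$. Its fiber over $\xi$ has dimension $4(D-h(\xi))$, and the lemma follows.
\end{proof}

The next lemma adapts the rank bound of \cite{DGOS18} to blocks of different sizes. Its proof follows the scaling method of \cite{BDWY11,DGOS18}.

\begin{lem}\label{lem:design}
Let $(T_\beta)_\beta$ be a finite family of finite-dimensional complex vector spaces. Consider finitely many equations $\sum_{\beta\in e}A_{e\beta}v_\beta=0$ in the unknowns $v_\beta\in T_\beta$, where all the linear maps $A_{e\beta}$ are injective. Suppose that each equation involves at most $k$ unknowns, that each unknown occurs in at least $c$ equations, and that two unknowns occur together in at most $t$ equations. Then the space of solutions has dimension at most $(tk/c)\sum_\beta\dim T_\beta$.
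\end{lem}

\begin{proof}
We may assume that the target of each equation is spanned by the images of its maps. Fix Hermitian metrics and $0<\lambda<c/k$. For Hermitian operators $Q_\beta\ge1$ on $T_\beta$, put
\[
N_e=\sum_{\beta\in e}A_{e\beta}Q_\beta A_{e\beta}^*,\qquad\Phi=\sum_e\log\det N_e-\lambda\sum_\beta\log\det Q_\beta .
\]
For $\beta\in e$, the operator $N_e$ is bounded below by a fixed positive multiple of $1+A_{e\beta}Q_\beta A_{e\beta}^*$. Since $A_{e\beta}$ is injective, $\log\det N_e\ge\log\det Q_\beta-O(1)$. Hence $\Phi\ge(c/k-\lambda)\sum_\beta\log\det Q_\beta-O(1)$, and $\Phi$ attains its minimum.

At the minimum, define $B_ev=N_e^{-1/2}\sum_{\beta\in e}A_{e\beta}Q_\beta^{1/2}v_\beta$. Then $P_e=B_e^*B_e$ is an orthogonal projection. The kernel of $M=\sum_eP_e$ has the same dimension as the space of solutions. The derivative of $\Phi$ is non-negative in every direction that increases $Q_\beta$. This says that the block diagonal part $\Delta$ of $M$ satisfies $\Delta\ge\lambda$.

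Put $P'_e=\Delta^{-1/2}P_e\Delta^{-1/2}$, and write $\sum_eP'_e=1+R$. The diagonal blocks of $R$ vanish, and $-1$ is an eigenvalue of $R$ with multiplicity $\dim\ker M$. Each off-diagonal block of $R$ is a sum of at most $t$ terms. Therefore
\[
\dim\ker M\le\|R\|_{\mathrm{HS}}^2\le t\sum_e\|P'_e\|_{\mathrm{HS}}^2\le\frac t\lambda\sum_e\tr P'_e=\frac t\lambda\sum_\beta\dim T_\beta .
\]
Let $\lambda$ tend to $c/k$.
\end{proof}

\subsection{A covector is rarely critical}
Let $\bw$ be as in Theorem \ref{thmC}, and let $\ell_f\ge p$ be the number of active letters in $w_f$. For $u\in\Z_{\ge0}^m$ put $|u|=\sum u_f$ and $\|u\|=\sum\ell_fu_f$. Set $\alpha=1/(64tk^4)$, so that $p\ge128/\alpha^2$.

Let $i$ be an occurrence of a variable $x_a$; we write $i\in a$. Denote by $f(i)$ the index of its word and by $\varepsilon_i$ its exponent. Let $\gamma_i\in H$ be the value of the prefix before $i$ if $\varepsilon_i=1$, and of the prefix ending with $i$ if $\varepsilon_i=-1$. Trivialize tangent spaces by right translation. The transpose of $d\varphi$ at $x\in H^r$ sends $\xi=(\xi_f)\in\hh^m$ to the vector with components
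\[
(J_x\xi)_a=\sum_{i\in a}\varepsilon_i\Ad(\gamma_i)^{-1}\xi_{f(i)} .
\]

Let $\sigma=(\sigma_f)_f$, where each $\sigma_f$ is a finite, possibly empty, tuple of elements of $\hh$. For $a\in V$ define
\[
S_a^\sigma(x)=\bigcap_{i\in a}\mathrm{Stab}_H\bigl(\gamma_i^{-1}\sigma_{f(i)}\bigr),\qquad E_a^\sigma(x)=\bigl(\mathrm{Lie}\,S_a^\sigma(x)\bigr)^\perp,
\]
and put
\[
Z(\sigma,\xi)=\{x\in H^r:(J_x\xi)_a\in E_a^\sigma(x)\text{ for all }a\in V\}.
\]

\begin{prop}\label{prop:critical}
Let $h_f=h(\xi_f)$, and let $s_f$ be the dimension of the orbit of $\sigma_f$. Then
\[
\codim Z(\sigma,\xi)\ge\alpha\|h\|-2\|s\| .
\]
\end{prop}

\begin{proof}
Put $c=4tk^2$, and fix $D\subseteq V$. The $D$-letters cut the words into possibly empty \emph{arcs}. Call an arc \emph{long} if it has at least $c$ active letters, and \emph{short} otherwise. For an arc $\beta$ of $w_f$, put $h_\beta=h_f$, and let $\xi_\beta$ be the image of $\xi_f$ under the inverse of the prefix preceding $\beta$. We bound the dimension of $Z(\sigma,\xi)$ by specifying a point $x$ in five stages.
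\begin{enumerate}
\item Specify $x_a$ for $a\notin D$. This takes $(r-|D|)\dim H$ parameters.
\item Specify $\gamma_i^{-1}\sigma_{f(i)}$ for all active occurrences $i$, and then the vectors $(J_x\xi)_a\in E_a^\sigma(x)$ for $a\in V$. This takes at most $2\|s\|$ parameters, since $\dim E_a^\sigma\le\sum_{i\in a}s_{f(i)}$.
\item Specify $\xi_\beta$ for the short arcs. This takes at most $\sum_{\beta\text{ short}}h_\beta$ parameters.
\item Specify $\xi_\beta$ for the long arcs. Each $a\in V\setminus D$ gives an affine linear equation on these vectors. Its coefficients are invertible operators, known from stage (1). Apply Lemma \ref{lem:design} to the tangent spaces of the orbits. It shows that this stage takes at most $\frac1{4k}\sum_\beta h_\beta$ parameters.
\item Specify $x_a$ for $a\in D$. At each occurrence $i\in a$, this element carries one known point of the orbit of $\xi_{f(i)}$ to another. So it lies in a subvariety of $H$ of codimension at least $\frac1k\sum_{i\in a}h_{f(i)}$.
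\end{enumerate}

Now let $D$ contain each active variable independently with probability $\theta=1/(4kc)$. In $w_f$, the expected number of $D$-letters is $\theta\ell_f$, and the expected number of arcs is $\theta\ell_f+1$. The expected number of short arcs is at most $2+\theta^2c\,\ell_f$. Averaging the bounds over $D$, and using $\alpha=\theta/(4k)$, we get
\[
\codim Z(\sigma,\xi)+2\|s\|\ge\sum_fh_f\Bigl(\frac{\theta\ell_f}k-2-\theta^2c\,\ell_f-\frac{\theta\ell_f+1}{4k}\Bigr)\ge\sum_fh_f(2\alpha\ell_f-3).
\]
This is at least $\alpha\|h\|$, since $\alpha\ell_f\ge3$.
\end{proof}

\subsection{The critical locus of a fiber}
Proposition \ref{prop:critical} bounds codimension in $H^r$. For a covector with a small orbit, this bound may be far below the codimension of a fiber. The following iteration gets around this difficulty.

\begin{prop}\label{prop:fiber}
For every $g\in H^m$, the set of critical points of $\varphi$ in $\varphi^{-1}(g)$ has codimension at least $m\dim H+2$ in $H^r$.
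\end{prop}

\begin{proof}
Suppose that $Y_0\subseteq\varphi^{-1}(g)$ is an irreducible set of critical points of codimension at most $m\dim H+1$. We construct vectors $\xi^1,\xi^2,\ldots\in\hh^m$ and irreducible locally closed sets $Y_0\supseteq Y_1\supseteq\cdots$. Writing $h^n_f=h(\xi^n_f)$ and $\sigma^n_f=(\xi^1_f,\dots,\xi^n_f)$, they will satisfy:
\begin{enumerate}
\item[(a)] $Y_n\subseteq Z_n:=Z(\sigma^{n-1},\xi^n)$.
\item[(b)] $\codim Y_n\le m\dim H+1+4\sum_{i\le n}|h^i|$.
\item[(c)] $h^1\ne0$, and $\|h^n\|\ge(8/\alpha)\|h^{n-1}\|$ for $n\ge2$.
\end{enumerate}
Since $h^n_f\le\dim H$, condition (c) gives a contradiction.

\emph{Choosing the next covector.} Suppose that $Y_n$ has been constructed. For $x\in Y_n$ consider the linear space
\[
\Xi_x=\{\eta\in\hh^m:(J_x\eta)_a\in E_a^{\sigma^n}(x)\text{ for all }a\in V\}.
\]
Assume that $\dim\Xi_x\ge e>0$ for generic $x$. By Lemma \ref{lem:growth}, $\Xi_x$ contains some $\eta$ with $\sum_fh(\eta_f)\ge e/4$. So there is a vector $h^{n+1}$, with $|h^{n+1}|\ge e/4$, such that the pairs $(x,\eta)$ with $\eta\in\Xi_x$ and $h(\eta_f)=h^{n+1}_f$ for all $f$ dominate $Y_n$.

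By Lemma \ref{lem:growth} again, these $\eta$ range over a set of dimension at most $4|h^{n+1}|$. Hence some $\eta=\xi^{n+1}$ occurs for a set of $x$ of codimension at most $4|h^{n+1}|$ in $Y_n$. This defines $Y_{n+1}$ satisfying (a) and (b). For $n=0$ we can take $e=1$, because $Y_0$ consists of critical points.

\emph{A lower bound for $\dim\Xi_x$ when $n\ge1$.} Let $\tau(x)$ record the inactive variables, and the points $\gamma^{-1}\sigma^n_f$ for all prefixes $\gamma$ of all the words $w_f$. The fiber $C_x$ of $\tau$ through $x$ is obtained by replacing each active $x_a$ with an arbitrary element of the coset $S_a^{\sigma^n}(x)\,x_a$. So $C_x$ is smooth, and $\Xi_x$ is the annihilator of $d\varphi(T_xC_x)$.

The conditions defining $Z_n$ depend only on $\tau(x)$. Therefore, for generic $x\in Y_n$,
\[
\dim Z_n\ge\dim\tau(Y_n)+\dim C_x,\qquad\dim_x(Y_n\cap C_x)=\dim Y_n-\dim\tau(Y_n).
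\]
Thus $Y_n\cap C_x$ has codimension at most $\codim Y_n-\codim Z_n$ in $C_x$ at $x$. Since $\varphi$ is constant on $Y_n$, this number also bounds the rank of $d\varphi$ on $T_xC_x$. By (b),
\[
\dim\Xi_x\ge\codim Z_n-1-4\sum_{i\le n}|h^i| .
\]

By (c), $\sum_{i<n}\|h^i\|\le\frac\alpha4\|h^n\|$. The orbit of $\sigma^{n-1}_f$ has dimension at most $\sum_{i<n}h^i_f$. So Proposition \ref{prop:critical} gives $\codim Z_n\ge\frac\alpha2\|h^n\|$. On the other hand,
\[
1+4\sum_{i\le n}|h^i|\le\frac9p\|h^n\|\le\frac\alpha4\|h^n\| .
\]
We may therefore take $e=\frac\alpha4\|h^n\|$. Then $\|h^{n+1}\|\ge p\,|h^{n+1}|\ge\frac{p\alpha}{16}\|h^n\|\ge\frac8\alpha\|h^n\|$, which is (c).
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmC}]
Every component of a fiber of $\varphi$ has codimension at most $m\dim H$. By Proposition \ref{prop:fiber} it contains a point where $\varphi$ is smooth, so equality holds. Hence $\varphi$ is flat. Its fibers are local complete intersections that are regular in codimension one, so they are normal.

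This holds for every $j$. Thus $\varphi_\bw$ is flat, and each connected component of one of its fibers is a normal local complete intersection all of whose jet schemes are normal. By the theorem of Ein and Musta\c{t}\u{a} \cite{EM04}, such a variety has terminal, and hence rational, singularities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
Take one variable for each edge and one boundary word for each face. This tuple is $(k,1,2^{19}k^8)$-sparse. If $\Sigma$ has $v$ vertices, then a choice of spanning tree identifies the fiber of the word map over the identity with $\mathrm{Hom}(\pi_1\Sigma,G)\times G^{v-1}$. Now apply Theorem \ref{thmC}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Put $L=\lfloor r^{0.44}\rfloor$, and cut the words into blocks of lengths between $L$ and $2L$. Call a variable active if it is not repeated within any block. Each of the following holds with probability tending to $1$.

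First, every variable occurs at most $k=\lceil2r^{0.05}\rceil$ times. This follows from Chernoff's inequality.

Second, any two blocks have at most $t=20$ variables in common. For a given pair this fails with probability at most $(4L^2/r)^{21}=O(r^{-2.52})$, and there are at most $r^{2.1}$ pairs.

Third, every block has at least $L/2$ active letters. The expected number of inactive variables is at most $2r^{0.49}$, so with probability tending to $1$ there are at most $\sqrt r$ of them. Fix a block and condition on the other blocks, assuming that at most $\sqrt r$ variables are repeated within one of them. Call a letter of the fixed block \emph{bad} if its variable is one of these, or has already appeared in the block. Given the previous letters, a letter is bad with probability at most $3/\sqrt r$. So there are at least $L/4$ bad letters with probability at most $2^{2L}(3/\sqrt r)^{L/4}$, and we can sum this over all blocks. A block has at most twice as many inactive letters as bad ones.

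The tuple of blocks is therefore $(k,20,L/2)$-sparse. Since $k^8=O(r^{0.4})$, Theorem \ref{thmC} applies to it for large $r$, and its jet maps are flat with normal fibers. The map $\varphi_\bw$ is the composition of the word map of the blocks with a smooth multiplication map. So its jet maps are also flat with normal fibers, and we conclude as in the proof of Theorem \ref{thmC}.
\end{proof}

\end{document}
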